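\documentclass{amsart}
\usepackage{amssymb,enumitem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bw}{\mathbf w}
\newcommand{\ve}{\varepsilon}
\newcommand{\cX}{\mathcal X}
\newcommand{\cR}{\mathcal R}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Weighted singular vectors on curves and manifolds]{The dimension of weighted singular vectors on curves and manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11J13, 11J83, 37A17}

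\begin{document}

\begin{abstract}
Let $\bw$ be a weight vector whose largest entry $w_1$ occurs only once. We prove that the totally irrational $\bw$-singular vectors have Hausdorff codimension at most $1/(1+w_1)$
\begin{itemize}
\item in every nondegenerate submanifold of $\R^n$ of dimension at least $2$;
\item in every nondegenerate curve in $\R^n$, when $n$ is even.
\end{itemize}
The bound is attained by almost every translate of any nondegenerate planar curve. It is not always attained: for an open set of weights with $w_1<2/n$, the singular points of the curve $(\xi,\dots,\xi^n)$ have dimension at least $1/540$ for all large $n$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and history}
Let $n\ge2$. A \emph{weight} is a vector $\bw=(w_1,\dots,w_n)$ with $w_1\ge\dots\ge w_n>0$ and $\sum w_j=1$. A point $\mathbf x\in\R^n$ is \emph{$\bw$-singular} if for each $\ve>0$ and all large $T$ the system
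\begin{equation}\label{sing}
|q_0+\mathbf q\cdot\mathbf x|\le\ve/T,\qquad |q_j|\le T^{w_j}\quad(1\le j\le n)
\end{equation}
has an integer solution with $\mathbf q\ne0$. We write $\Sing(\bw)$ for the set of these points, and $\Sing^*(\bw)$ for the totally irrational ones, that is, those lying in no rational affine hyperplane. Throughout, $\dim$ is Hausdorff dimension.

Khintchine \cite{Kh} constructed the first totally irrational singular vectors. For equal weights their dimension is $n^2/(n+1)$, by Cheung \cite{Ch} and Cheung and Chevallier \cite{CC}; see also \cite{DFSU}. The weighted form of this formula is
\begin{equation}\label{ambient}
\dim\Sing(\bw)=n-\frac1{1+w_1}.
\end{equation}
Liao, Shi, Solan and Tamam \cite{LSST} proved it for $n=2$, and Kim and Park \cite{KP} proved the lower bound for all $n$. The exact dimension for general $n$ is the subject of the recent preprint \cite{YZ}, which our proofs do not use.

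Less is known on submanifolds. Kleinbock, Moshchevitin and Weiss \cite{KMW} found uncountably many points of $\Sing^*(\bw)$ on every connected analytic submanifold of dimension at least $2$ that lies in no rational hyperplane. Kleinbock, Moshchevitin, Warren and Weiss \cite{KMWW} turned the argument into an abstract theorem, and showed that it gives strong intersection properties; see also \cite{DT}. These constructions give no information on dimension. They also break down on curves, as noted in \cite[\S4]{KMWW}, because one has to move inside the intersection of the manifold with a rational hyperplane.

The published examples on nonlinear curves that we know of concern equal weights and rely on algebraic identities. They are due to Roy \cite{R1,R2} for rational conics, and to Moshchevitin \cite{Mo} for graphs of rational polynomials. For upper bounds on affine subspaces see \cite{SY2}, and for weighted singular vectors on self-similar sets see \cite{KP2}.

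\subsection{The main result}
A smooth submanifold of $\R^n$ is \emph{nondegenerate} if at each point the partial derivatives of all positive orders of a parametrization span $\R^n$. A connected analytic submanifold is nondegenerate exactly when it lies in no affine hyperplane.

\begin{theorem}\label{main}
Let $\bw$ be a weight with $w_1>w_2$, and let $Y\subset\R^n$ be a nondegenerate submanifold of dimension $d\ge1$. If $d=1$, assume that $n$ is even. Then
\[
\dim\big(Y\cap\Sing^*(\bw)\big)\ge d-\frac1{1+w_1}.
\]
\end{theorem}

The theorem applies to every open subset of $Y$, and it makes no arithmetic assumption on $Y$. For $Y=\R^n$ it gives a new proof of the lower bounds of \cite{LSST,KP} when $w_1>w_2$. The bound is best possible in the following sense.

\begin{corollary}\label{translate}
Let $\bw$ and $Y$ be as in Theorem \ref{main}, and suppose that \eqref{ambient} holds. Then equality holds in Theorem \ref{main} for almost every translate of $Y$. In particular, if $n=2$ and $w_1>w_2$, then almost every translate of a nondegenerate curve meets $\Sing^*(\bw)$ in a set of dimension exactly $w_1/(1+w_1)$.
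\end{corollary}

\subsection{The codimension is not inherited}
Nondegenerate manifolds inherit many Diophantine properties of $\R^n$, so one might expect equality in Theorem \ref{main} for every $Y$. This is false by a wide margin.

\begin{theorem}\label{veronese}
Let $0<\eta\le1/2$, $m\ge2$ and $n\ge2m$. There is a set $E$ of transcendental real numbers with $\dim E\ge\eta^2/60$ such that $(\xi,\xi^2,\dots,\xi^n)\in\Sing^*(\bw)$ for every $\xi\in E$ and every weight satisfying
\begin{equation}\label{weights}
2m\,w_m\ge1+\eta,\qquad 2m\,w_{2m}\ge1/2.
\end{equation}
Moreover, $\ve/T$ in \eqref{sing} can be replaced by $T^{-1-\eta/3}$.
\end{theorem}

Take $m=\lfloor n/2\rfloor$ and $\eta=1/3$. For large $n$ there is a nonempty open set of weights satisfying \eqref{weights} and $w_2<w_1<2/n$. For these weights, inheritance would give dimension less than $2/n$, while the dimension is at least $1/540$. With smaller $\eta$ one obtains counterexamples in which $w_1/w_n$ is arbitrarily close to $1$.

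\subsection{The method}
As in \cite{Ch,CC}, the trajectories we build make long excursions into the cusp of the space of lattices, linked by short transitions. On a curve, a long excursion confines us to a tiny neighborhood of one point of a rational hyperplane. We have no control over the Diophantine properties of that point.

We get around this in three steps. In \S\ref{sec:limits} we find a condition on the end of an excursion that makes many new hyperplanes available. In \S\ref{sec:exc} a maximality argument shows that the condition can be met, whatever the Diophantine type of the point, unless an exact linear relation holds. If such a relation holds for every available hyperplane, the lattice carries a rational symplectic form, which is impossible when $n+1$ is odd. Finally, in \S\ref{sec:proof}, compactness lets us iterate. This last step resembles the recurrent compact set criterion of Moreira and Yoccoz \cite{MY}.

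Theorem \ref{veronese} is proved in \S\ref{sec:ver}, independently of the rest.

\section{Lattices and arcs}

\subsection{Reduction to curves and surfaces}\label{reduction}
A nonzero affine function vanishes to finite order at each point of $Y$, so its zero set on $Y$ has dimension at most $d-1$. It is therefore enough to prove Theorem \ref{main} with $\Sing(\bw)$ in place of $\Sing^*(\bw)$.

Suppose that the derivatives of order less than $b$ span $\R^n$ at the origin of a chart. For large $D$, the Taylor series of $1,x_1,\dots,x_n$ along the path $(s^{D+b},s^{D+b^2},\dots,s^{D+b^d})$ are linearly independent. Their Wronskian is then nonzero at some nearby point. Translating this path in the chart, we fiber an open subset of $Y$ by curves with nonvanishing Wronskian, on which $x_1$ is a coordinate.

By Marstrand's slicing inequality \cite[Ch.~7]{Fa}, it now suffices to treat the cases $d=1$ and $d=2$, with
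\[
\varphi(x,z)=\big(x,f_2(x,z),\dots,f_n(x,z)\big),\qquad \det(\partial_x\varphi,\dots,\partial_x^n\varphi)\ne0 .
\]
Here $(x,z)$ ranges over a small closed square well inside the domain of $\varphi$, and $z$ is absent if $d=1$. If $d=2$, let $l$ be the least index with $\partial_zf_l\not\equiv0$, and choose the square so that $\partial_zf_l$ does not vanish. Put
\[
N=n+1,\qquad \kappa=1+w_1,\qquad \kappa'=1+w_l .
\]

\subsection{The flow}
Write $v\in\R^N$ as $(v_0,v_1,v')$ with $v'\in\R^{n-1}$, and put $\bar v=(v_1,v')$. Norms are Euclidean, $e_0,\dots,e_n$ is the standard basis, and
\[
V=\R e_0+\R e_1,\qquad V'=\{v_0=v_1=0\},\qquad \omega(v,a)=v_0a_1-v_1a_0 .
\]
Let $\cX$ be the space of unimodular lattices in $\R^N$. For $y\in\cX$, let $\lambda(y)$ be the length of a shortest nonzero vector, and let $y^*$ be the dual lattice. The word \emph{rational} refers to the $\Q$-structure defined by the lattice under discussion. Put
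\[
g_t=\diag(e^t,e^{-w_1t},\dots,e^{-w_nt}),\qquad u(\zeta)v=v+(\zeta\cdot\bar v)e_0\quad(\zeta\in\R^n).
\]
Let $u_s=u(s,0)$ and $U=\{u_s:s\in\R\}$, so that $g_tu_sg_{-t}=u_{se^{\kappa t}}$. Finally, let
\[
\Lambda(x,z,t)=g_t\,u\big(\varphi(x,z)\big)\Z^N .
\]
By Dani's correspondence \cite{Da}, $\varphi(x,z)$ is $\bw$-singular if and only if $\lambda(\Lambda(x,z,t))\to0$ as $t\to\infty$. A direct computation gives
\begin{align}
\Lambda(x+se^{-\kappa t},z,t)&=u\big(s,\,O(|s|e^{-(w_1-w_2)t})\big)\,\Lambda(x,z,t),\label{movex}\\
\Lambda(x,z+\sigma e^{-\kappa't},t)&=u\big(0,\,\sigma\xi+o(1)\big)\,\Lambda(x,z,t)\qquad(|\sigma|\le1).\label{movez}
\end{align}
Here $\xi=\xi(x,z)$ lies in a compact set $\Xi\subset\R^{n-1}\smallsetminus\{0\}$. The term $o(1)$ is bounded and tends to $0$ uniformly as $t\to\infty$.

\subsection{Arcs and quoted results}
An \emph{arc} is a path $(y(s))_{s\in J}$ in $\cX$, with $J$ a compact interval, which is either \emph{straight}, $y(s)=u_sy$, or \emph{curved}, $y(s)=\Lambda(se^{-\kappa t},z,t)$. All intervals have positive length. We use four known facts.

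\begin{itemize}[leftmargin=3em]
\item[(K1)] For each compact $K\subset\cX$ and $\eta>0$ there is a compact $K'\subset\cX$ such that every arc meeting $K$ spends at most a proportion $\eta$ of its time outside $K'$.
\item[(K2)] There is $\ve_0\in(0,1)$ such that, if $\lambda<\ve_0$ on the whole orbit $Uy$, then $y$ has a nonzero proper $U$-invariant rational subspace.
\item[(R)] For each $y\in\cX$ one has $\overline{Uy}=Gy$ for a connected group $G\supset U$ whose Lie algebra is rational. The orbit $u_sy$ equidistributes in $Gy$ as $s\to\infty$.
\item[(E)] For fixed $z$, and $x$ in a fixed interval, the lattices $\Lambda(x,z,t)$ equidistribute in $\cX$ as $t\to\infty$.
\end{itemize}
Facts (K1) and (K2) are standard consequences of quantitative nondivergence \cite[\S3 and Theorem 5.2]{KM}. The constants are uniform in $z$ because the Wronskian is bounded away from zero. Fact (R) is Ratner's theorem \cite{Ra} together with \cite[Proposition 3.2]{Sh1}. Fact (E) is \cite[Theorem 1.1]{SY1}, which extends \cite{Sh2}.

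\emph{Convention.} Limits in the index $i$ are taken along a fixed nonprincipal ultrafilter. The symbols $\ll$, $\asymp$, $O$ and $o$ for sequences have the corresponding meaning, and ``most $i$'' means a set of $i$ in the ultrafilter. This only spares us from passing to subsequences.

A sequence of arcs $(y_i(s))_{s\in J_i}$ is \emph{admissible} if $L_i=|J_i|\to\infty$, the arcs meet a fixed compact set, and, in the curved case, their times $t$ tend to infinity. By (K1) and \eqref{movex}, the normalized length measures on the arcs then converge to a $U$-invariant probability measure $\mu$, the \emph{limit measure}.

\section{Limits of unblocked arcs}\label{sec:limits}

Fix an admissible sequence. A \emph{position} is a sequence $s_i\in J_i$ for which $y_i(s_i)$ converges to some $y\in\cX$. Each $p\in y^*$ is then the limit of vectors $p^{(i)}\in y_i(s_i)^*$, which are unique for most $i$. For a sequence $\ell=(\ell_i)$ with $\ell_i\gg1$, put
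\[
D(\ell)=\{p\in y^*:\ \ell_i|p^{(i)}_0|\ll1\},\qquad \chi(p)=\lim\ell_ip_0^{(i)}\quad(p\in D(\ell)).
\]
Then $D(\ell)$ is a primitive subgroup of $y^*$, and $\chi$ extends linearly to its span. Suppose that $s_i+\sigma_i\ell_i$ is another position and that $\sigma_i\to\sigma\in\R$. By \eqref{movex}, the map
\begin{equation}\label{Tsigma}
T_\sigma p=p-\sigma\chi(p)e_1
\end{equation}
is an isomorphism from $D(\ell)$ onto the group $D(\ell)$ of the new position.

\begin{definition}
An admissible sequence is \emph{unblocked} if, at every position, $e_1$ is not in the real span of $D(L)$, where $L=(L_i)$.
\end{definition}

\begin{lemma}\label{short}
Let $\mu$ be the limit measure of an unblocked sequence, and let $\ve>0$. Then $\mu$ gives positive mass to the open set $\mathcal S$ of lattices containing a vector $v$ with $v_1\ne0$ and $|\bar v|<\ve$.
\end{lemma}

\begin{proof}
Let $O=\{\zeta\in\R^n:\zeta_1\ne0,\ |\zeta|<\ve\}$, and suppose that $\mu(\mathcal S)=0$. Exhausting $\mathcal S$ slowly by compact sets, we find sets $B_i^0\subset J_i$ with $|B_i^0|=o(L_i)$ such that no position outside $B_i^0$ has its limit in $\mathcal S$.

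Let $B_i^{j+1}$ be the union of $B_i^j$ and the set where the maximal function of the indicator of $B_i^j$ exceeds $(|B_i^j|/L_i)^{1/2}$. By the Hardy--Littlewood inequality, $|B_i^j|=o(L_i)$ for each $j$. By (K1) there is a position in the middle third of $J_i$ and outside $B_i^N$. Since the sequence is unblocked, the following statement holds there with $\ell=L$:
\begin{equation}\label{integral}
\text{there is $\zeta\in O$ with $\zeta\cdot\bar p\in\Z$ for all $p\in D(\ell)$.}
\end{equation}

Suppose that \eqref{integral} holds at a position $(s_i)$ outside $B_i^{j+1}$, with limit $y$, for a sequence $\ell\ll L$ tending to infinity. We will find a position outside $B_i^j$, at distance $o(L_i)$, and another such sequence, for which \eqref{integral} holds with a group of larger rank. This gives a contradiction after $N$ steps, because $D(\ell)\subset\{p_0=0\}$ whenever $\ell_i\to\infty$.

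The sequences $|p_0^{(i)}|$, for $p\in y^*\smallsetminus D(\ell)$, have finitely many orders of magnitude, since vectors giving different orders are linearly independent. Let $1/\ell_i^+$ be one of smallest order. Then $1\ll\ell_i^+=o(\ell_i)$. The group $D^+=D(\ell^+)$ strictly contains $D(\ell)$, and the corresponding map $\chi:D^+\to\R$ has kernel exactly $D(\ell)$. By Kronecker's theorem, the multiples $\theta\chi$ with $\theta$ large are dense in the torus $\operatorname{Hom}(D^+/D(\ell),\R/\Z)$. By \eqref{integral}, this torus contains the map $p\mapsto\zeta\cdot\bar p$.

On $D^+$ the coordinate $p_0$ is a constant multiple of $\chi(p)$. Hence the linear map
\[
\R^n\times\R\to\operatorname{Hom}(D^+,\R),\qquad(\zeta,\theta)\mapsto\big(p\mapsto\zeta\cdot\bar p-\theta\chi(p)\big)
\]
is surjective, and therefore open. It follows that there are pairs $(\zeta,\theta)\in O\times\R$, with $\theta$ arbitrarily large, such that
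\begin{equation}\label{lift}
\zeta\cdot\bar p-\theta\chi(p)\in\Z\qquad(p\in D^+).
\end{equation}

If $\ell^+$ were bounded, then $D^+=y^*$, and \eqref{lift} would give $v\in y$ with $\bar v=\zeta$. This is impossible, as $y\notin\mathcal S$. So $\ell_i^+\to\infty$.

Now \eqref{lift} says that $\zeta$ is integral on $T_\sigma D^+$ for $\sigma=\theta/\zeta_1$. The map $T_\sigma$ is injective on the span of $D^+$ for all but at most one $\sigma$, and we may avoid that value. Then there is a compact interval $\Sigma$ around $\sigma$ such that, for each $\sigma'\in\Sigma$, some element of $O$ is integral on $T_{\sigma'}D^+$.

The set $B_i^j$ has density $o(1)$ in $s_i+\ell_i^+\Sigma$, because $s_i\notin B_i^{j+1}$. Apply (K1) to an interval of length $O(\ell_i^+)$ containing both $s_i$ and $s_i+\ell_i^+\Sigma$. We obtain a position in $(s_i+\ell_i^+\Sigma)\smallsetminus B_i^j$. By \eqref{Tsigma}, statement \eqref{integral} holds there for $\ell^+$.
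\end{proof}

Call $y$ \emph{algebraic} if some nonzero multiple of $e_1$ has algebraic coordinates in a basis of $y^*$.

\begin{lemma}\label{transc}
The limit measure of an unblocked sequence gives zero mass to the set of algebraic lattices.
\end{lemma}

\begin{proof}
For algebraic $y$, let $p^1,\dots,p^k\in\mathbb C^N$ span the Galois conjugates of the line $\mathbb Ce_1$. Scale them so that their product is a primitive element of $\operatorname{Sym}^k y^*$, and put $h(y)=\prod|p^j|$. The algebraic lattices in a compact set with bounded $k$ and $h$ form a compact set $\mathcal A$. It suffices to show that $\mu(\mathcal A)=0$.

Suppose not. Then there are sets $E_i\subset J_i$ with $|E_i|\gg L_i$ such that every sequence $s_i\in E_i$ is a position with limit in $\mathcal A$. By the Vitali covering lemma, there are $c>0$ and $s_i\in E_i$ with
\begin{equation}\label{dense}
|E_i\cap[s_i-r,s_i+r]|\ge cr\qquad(0<r\le L_i).
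\end{equation}
Let $y$ be the limit at this position. Let $D$ be the intersection of $y^*$ with the span of $p^1,\dots,p^k$, which is a rational subspace containing $e_1$. Since the sequence is unblocked, $D\not\subset D(L)$. So there is $\ell=o(L)$ such that $D\subset D(\ell)$ and $\chi|_D\ne0$.

By \eqref{dense} there are positions $s_i+\sigma_i\ell_i\in E_i$ for which $\sigma=\lim\sigma_i$ is finite and $|\sigma|$ is arbitrarily large. The limit $y_\sigma$ lies in $\mathcal A$, and $T_\sigma D$ is a primitive subgroup of $y_\sigma^*$. Since $T_\sigma$ preserves $\R e_1$, we get $h(y_\sigma)=\prod|T_\sigma p^j|$. As $|\sigma|\to\infty$, each factor is constant or tends to infinity. At least one is not constant, because $\chi|_D\ne0$. This contradicts the boundedness of $h$ on $\mathcal A$.
\end{proof}

If $v_1\ne0$, the \emph{root} of $v$ is $r(v)=-v_0/v_1$.

\begin{definition}
A vector $v\in y$ with $v_1\ne0$ is \emph{$\ve$-accessible} if $\lambda(g_tu_{r(v)}y)<\ve$ for all $t\ge0$. A lattice is \emph{$\ve$-rich} if it has finitely many $\ve$-accessible vectors $v$, called \emph{witnesses}, for which the vectors $(v_0v',v_1v')$ span $\R^{2n-2}$. The set of $\ve$-rich lattices is denoted $\cR_\ve$.
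\end{definition}

We have $g_tu_{r(v)}v\to0$, so only a bounded range of $t$ matters in this definition. Hence accessibility is an open condition, and $\cR_\ve$ is open. Accessibility depends only on the root and is preserved by $U$. It holds if $v_1\neq0$ and $|\bar v|<\ve$.

Call $y$ \emph{flat} if $y\cap V'\ne0$. A vector in $V'$ is fixed by $U$ and contracted by $g_t$. So if $y$ is flat and has an $\ve$-accessible vector $v$, then
\begin{equation}\label{flat}
\lambda(g_tu_sy)<\ve\quad\text{for all $t\ge0$ and all $s$ near $r(v)$.}
\end{equation}
In that case all lattice vectors in an open cone are accessible, and $y$ is $\ve$-rich. In particular $\cR_\ve\ne\varnothing$.

\begin{proposition}\label{rich}
Let $\mu$ be the limit measure of an unblocked sequence, and suppose that $\lambda<\ve_0$ on its support. Then $\mu(\cR_\ve)>0$ for every $\ve>0$.
\end{proposition}

\begin{proof}
By Lemmas \ref{short} and \ref{transc}, the support of $\mu$ contains a lattice $y$ that is not algebraic and has an $\ve$-accessible vector $v$. Applying an element of $U$, we may assume that $v_0=0$. It suffices to show that $y$ is $\ve$-rich, and we may assume that $y$ is not flat. Let $G$ be given by (R).

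\smallskip\noindent\textbf{Step 1: $G$ does not preserve $V'$.}
Suppose that it does. Let $\phi$ be the linear form $a\mapsto a_1$, so that $E=e_0\otimes\phi$ generates $U$. By (K2) there is a nonzero proper rational subspace $W$ that either contains the image of $E$ or lies in its kernel. The elements of $\operatorname{Lie}(G)$ with the same property form a rational subspace $\mathfrak t$ containing $E$.

Each rational $B\in\mathfrak t$ kills a nonzero lattice vector, and this vector is not in $V'$. So the map induced by $B$ on $\R^N/V'$ has determinant $0$. By density the same is true for all $B\in\mathfrak t$.

Since $y$ is not algebraic, there is a derivation $\partial$ of $\R$ over $\Q$ such that $\partial\phi\notin\R\phi$. Here $\partial$ acts on coordinates in a basis of $y$, so it preserves every rational subspace. Thus
\[
B=\partial E=\partial e_0\otimes\phi+e_0\otimes\partial\phi\in\mathfrak t .
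\]
From $BV'\subset V'$ we get $\partial\phi|_{V'}=0$, and hence $c=(\partial\phi)(e_0)\ne0$. Now $Be_0=ce_0$, while $\phi(Be_1)=\phi(\partial e_0)=-c$ because $\phi(e_0)=0$. The induced determinant is $-c^2\ne0$, a contradiction.

\smallskip\noindent\textbf{Step 2: Accessible vectors in $Gy$.}
Let $\xi\in\R^{n-1}$ be nonzero. We show that some lattice in $Gy$ has an $\ve$-accessible vector $a$ with $\xi\cdot a'\ne0$.

For $\gamma\in G$ put $\psi_\gamma(a)=\omega(\gamma v,\gamma a)$, so that $\psi_1(a)=-v_1a_0$. Suppose that $\psi_\gamma$ is proportional to $\psi_1$ for all $\gamma$ near $1$. Then $\gamma^{-1}V'\subset\{a_0=0\}$ for these $\gamma$, and by analyticity for all $\gamma\in G$. As $U\subset G$, this gives $GV'=V'$, contrary to Step 1.

So there is $\gamma$, joined to $1$ by an arbitrarily short path in $G$, with $\psi_\gamma$ not proportional to $\psi_1$. The closure of the open cone $\{\psi_1\psi_\gamma<0\}$ contains $\ker\psi_1$. Hence this cone contains a vector $b\in y$ whose direction is arbitrarily close to that of $(0,1,\xi)$. At some point $\gamma'$ of the path we have $\omega(\gamma'v,\gamma'b)=0$. Then $a=\gamma'b$ has the same root as the accessible vector $\gamma'v$, and $\xi\cdot a'\ne0$.

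\smallskip\noindent\textbf{Step 3: Conclusion.}
Suppose that $y$ is not $\ve$-rich. Then there is $(\xi_0,\xi_1)\ne0$ such that $(\xi_1-r(b)\xi_0)\cdot b'=0$ for all accessible $b\in y$. Apply Step 2 with $\xi=\xi_0$ if $\xi_0\neq0$, and with $\xi=\xi_1$ otherwise. By (R), the resulting lattice is a limit of lattices $u_sy$ with $s\to\infty$. So $y$ has accessible vectors $b$ with $r(b)\to\infty$ and $b'\to a'$. This gives $\xi\cdot a'=0$, a contradiction.
\end{proof}

\section{Long excursions}\label{sec:exc}

Let $v\in y$ with $v_1\neq0$. Call $v$ \emph{free} if $y$ is flat, or if $(v_0,v_1,0)$ is not in the real span of $\{a\in y:\omega(v,a)=0\}$. The next lemma is the only place where the parity of $n$ matters.

\begin{lemma}\label{parity}
Let $y$ be $\ve$-rich, with a given set of witnesses.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $n$ is even, some witness is free.
\item For any $n$ and any $\xi\ne0$, the image of some witness is free in $u(0,\sigma\xi)y$, for all but countably many $\sigma$ for which these images are still witnesses.
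\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that no witness is free; in particular $y$ is not flat. Let $\mathcal F$ be the smallest rational space of alternating forms that contains $\omega$. If $v,a\in y$ and $\omega(v,a)=0$, then $\Omega(v,a)=0$ for all $\Omega\in\mathcal F$. Hence each witness $v$ satisfies
\[
\Omega\big((0,0,v'),(v_0,v_1,0)\big)=\Omega\big(v,(v_0,v_1,0)\big)=0\qquad(\Omega\in\mathcal F).
\]
By the spanning property, $\Omega(V',V)=0$ for all $\Omega\in\mathcal F$.

Choose a rational $\Omega\in\mathcal F$ with $\Omega(e_0,e_1)\ne0$. Its kernel is rational and lies in $V'$, so it is zero. Thus $\Omega$ is symplectic and $N$ is even, which proves (a).

Moreover, $V'$ is the $\Omega$-orthogonal complement of $V$. The matrices $u(0,\sigma\xi)$ fix $V$ pointwise and send $V'$ to distinct subspaces. So distinct exceptional values of $\sigma$ in (b) give distinct rational forms on $y$, and there are only countably many of those.
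\end{proof}

Given $\ve$, call an interval $I$ \emph{endless for $y$} if $\lambda(g_tu_sy)<2\ve$ for all $s\in I$ and $t\ge0$. The family $(g_tu_sy)_{s\in I}$ is a straight arc of length $|I|e^{\kappa t}$.

\begin{lemma}\label{excursion}
For each $i$, let $v^i\in y_i$ be free and $\ve$-accessible, with root $0$. Suppose that no subinterval of $[-1,1]$ is endless for $y_i$. If $H_i\ge i$ is large enough in terms of $y_i$ and $v^i$, then there are intervals $I_i$ and times $t_i$ such that
\begin{enumerate}[label={\rm(\roman*)}]
\item $\sup_{s\in I_i}|s|\to0$, \ $t_i\ge H_i-O(1)$, \ and \ $|I_i|e^{t_i}\gg1/H_i$;
\item $\lambda(g_tu_sy_i)\le\ve+o(1)$ uniformly for $s\in I_i$ and $0\le t\le t_i$;
\item the arcs $(g_{t_i}u_sy_i)_{s\in I_i}$ form an admissible unblocked sequence.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $i$. By \eqref{flat}, $y$ is not flat. We may assume that all sublattices of $y$ have covolume at least $1/H$. For a pair $(I,t)$, put $L=|I|e^{\kappa t}$ and
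\[
\|a\|_{I,t}=\big|\diag(L^{-1},1,\dots,1)\,g_tu_sa\big|,
\]
where $s$ is the midpoint of $I$. Another choice of $s\in I$ changes this norm by a bounded factor. The norm decreases when $t$ increases, and when $I$ is dilated about its midpoint. Call a sequence of lattice vectors \emph{tiny} if their norms tend to $0$.

\smallskip\noindent\textbf{Step 1: A pair of maximal rank.}
A \emph{candidate} is a sequence $(I,t)$ that satisfies (i) and (ii), and for which $v$ is tiny. One example is $t=H$ and $I=[-e^{-H}/H,\,e^{-H}/H]$. Indeed, in this example (ii) holds by continuity up to a time depending on $y$ and $v$, and after that time $g_tu_sv$ is short.

Given a candidate, let $\hat t$ be the first time $\ge t$ at which $\lambda(g_{\hat t}u_sy)\ge\ve$ for some $s\in I$. It exists because $I$ is not endless. Then $(I,\hat t)$ is a candidate whose arcs are admissible. We call it the \emph{completion} of $(I,t)$.

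The \emph{rank} of a completion is the number of successive minima of $y$ that tend to $0$ in its norm. Choose a completion $(I,t)$ of maximal rank $k$. Let $W\subset y$ be the primitive sublattice of rank $k$ spanned by tiny vectors. It contains $v$.

At any position, the vectors $p^{(i)}$ with $p\in D(L)$ have integer pairings tending to $0$ with the images of tiny vectors. So they annihilate the image of $W$. If $k=N$, it follows that $D(L)=0$, and we are done. Assume from now on that $k\le n$.

Write the Pl\"ucker vector of $W$ as
\[
e_0\wedge\mathbf a+e_0\wedge e_1\wedge\mathbf b+e_1\wedge\mathbf c+\mathbf d,\qquad \mathbf a,\mathbf b,\mathbf c,\mathbf d\in\textstyle\bigwedge V'.
\]
The Pl\"ucker vector of $\diag(L^{-1},1,\dots,1)g_tu_sW$, multiplied by $L$, has four orthogonal components. Their lengths are
\[
\sA=e^t|g_t(\mathbf a+s\mathbf c)|,\quad \sB=e^{(1-w_1)t}|g_t\mathbf b|,\quad \sC=|I|e^t|g_t\mathbf c|,\quad \sD=L|g_t\mathbf d|.
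\]
We regard these as functions of $I$, $t$ and $s$. Since $k\le n$, each of them is multiplied by at least $e^{w_n\sigma}$ when $t$ increases by $\sigma$. Also
\begin{equation}\label{covol}
\operatorname{covol}(g_tu_sW)\asymp\max(\sA,\sB,\sC/L,\sD/L).
\end{equation}
The quantities $\sC/L$ and $\sD/L$ do not depend on $I$, and they are nonincreasing in $t$. They are multiplied by at most $e^\sigma$ when $t$ decreases by $\sigma$.

The arcs of $(I,t)$ meet a compact set, so all successive minima of $y$ for $\|\cdot\|_{I,t}$ are $\ll1$. The last $N-k$ of them are therefore $\asymp1$. By Minkowski's second theorem,
\begin{equation}\label{one}
\max(\sA,\sB,\sC,\sD)\asymp1\qquad(s\in I).
\end{equation}
Maximality of $k$ has the following consequence.

\begin{itemize}
\item[$(*)$] If $W$ is spanned by tiny vectors for a candidate $(I',t')$, then \eqref{one} holds for its completion. Hence $\sA,\sB,\sC,\sD\ll1$ at $(I',t')$. If one of them is $\gg1$ there, then $\hat t'=t'+O(1)$.
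\end{itemize}

\smallskip\noindent\textbf{Step 2: Dilating the interval.}
Let $I'$ be a dilate of $I$ about its midpoint, by a factor at least $1$, such that $\sC\ll1$ and $\sD\le t$ at $(I',t)$. We claim that $(I',t-\sigma_0)$ is a candidate for every sufficiently large constant $\sigma_0$.

For $s\in I$, both $|\mathbf a+s\mathbf c|$ and $|\mathbf b|$ are $\ll e^{-w_nt}$. Hence $|\mathbf c|+|\mathbf d|\gg1/H$. This gives $|I'|\ll tHe^{-w_1t}\to0$, and (i) follows.

To prove (ii), put $L'=|I'|e^{\kappa t}$ and $e^{\sigma_1}=L'/t^2$. We have $\sA,\sB\ll1$ on $I'$ at time $t$. So for $\sigma_0\le\sigma\le\sigma_1$, the covolume \eqref{covol} at time $t-\sigma$ is $\ll e^{-w_n\sigma_0}+1/t$. Minkowski's theorem gives $\lambda<\ve$ at these times. At times $t'\le t-\sigma_1$ we have
\[
|I'|e^{\kappa t'}\le t^{2\kappa}(L')^{-w_1}\to0 .
\]
So at these times (ii) for $I'$ follows from (ii) for $I$. This proves the claim.

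Now dilate $I$ by the factor $\max\big(1,\min(1/\sC,\,t/\sD)\big)$. By $(*)$, the new value of $\sD$ is $\ll1$. The minimum is therefore $1/\sC$, and the new value of $\sC$ is $\asymp1$. Replacing $I$ by this dilate, we have
\begin{equation}\label{normal}
\sC\asymp1,\qquad \sA,\sB,\sD\le K\qquad\text{on $I$ at time $t$,}
\end{equation}
for a constant $K$.

\smallskip\noindent\textbf{Step 3: Following $W$.}
Let $t'\ge t$ be any sequence of times. Let $s'$ minimize $\sA$ over $\R$ at time $t'$. Let $I'$ be the interval centered at $s'$ for which $\sC=1$ at $(I',t')$. We claim that $(*)$ applies to $(I',t'-\sigma_0)$ for a large constant $\sigma_0$, provided that $\min_s\sA\le K$ and $\sB\le K$ at time $t'$.

Indeed, $\sA\le K+1$ on $I'$ at time $t'$, and hence at time $t$. By \eqref{normal}, $I'$ lies in a bounded dilate of $I$. So Step 2 gives (ii) up to time $t-\sigma_0$. From then until $t'-\sigma_0$, it follows from \eqref{covol}. Condition (i) holds because
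\[
|I'|e^{t'}=|g_{t'}\mathbf c|^{-1}\ge|g_t\mathbf c|^{-1}\asymp|I|e^t .
\]
Finally, $\sA,\sB\ll\sC$ at $(I',t')$. So on the span of $W$ the norm $\|\cdot\|_{I',t'}$ is comparable to the norm of the last $n$ coordinates of $g_{t'}a$, which is at most $\|a\|_{I,t}$. Thus the tiny vectors of $W$ stay tiny, and the claim is proved. In particular,
\begin{equation}\label{Dbounded}
\sD\ll\sC=1\qquad\text{at }(I',t').
\end{equation}

\smallskip\noindent\textbf{Step 4: The choice of $t'$.}
Suppose first that, for most $i$, we have $\mathbf b=0$ and $\mathbf a+s\mathbf c=0$ for some $s$. Then $W\subset\{a_0+sa_1=0\}$, and $s=0$ because $v\in W$. Since $v$ is free, $e_1$ is not in the span of $W$. Hence $\mathbf d\ne0$, and there is $\xi$ with $a_1=\xi\cdot a'$ on $W$. It follows that $\mathbf c$ is the contraction of $\mathbf d$ with $\xi$, and so
\[
\sC/\sD\le|\xi|\,e^{(w_2-w_1)t'}\quad\text{at time }t'.
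\]
As $w_1>w_2$, a sufficiently large choice of $t'$ contradicts \eqref{Dbounded}.

We can therefore choose $t'\ge t$ with $\max(\min_s\sA,\sB)=K$ at time $t'$. Let $S$ be the limit of the spans of $\diag(1/L',1,\dots,1)g_{t'}u_{s'}W$, where $L'=|I'|e^{\kappa t'}$. By \eqref{Dbounded}, the coordinate $a_1$ is not identically zero on $S$.

Suppose that $\sB\to0$. Then $a_0$ is a multiple of $a_1$ on $S$. So the limits of $e^{t'}g_{t'}(\mathbf a+s'\mathbf c)$ and $|I'|e^{t'}g_{t'}\mathbf c$ are proportional. But they have lengths $K$ and $1$, and they are orthogonal by the choice of $s'$. Hence $\sB\gg1$.

By $(*)$, the completion $(I',\hat t')$ of $(I',t'-\sigma_0)$ satisfies $\sB\asymp\max(\sA,\sB,\sC,\sD)$ on $I'$. So for each $s\in I'$, the span of $g_{\hat t'}u_sW$ contains a bounded vector of the form $(0,1,b')$. At any position, $D(L)$ is orthogonal to the limit of these vectors, and $e_1$ is not. The completion is therefore unblocked.
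\end{proof}

In the next proposition it is essential that $K$ and $\delta$ depend neither on $y$ nor on $T$.

\begin{proposition}\label{move}
Let $0<2\ve<\ve_0$. There are a compact set $K\subset\cR_{\ve/2}$ and $\delta>0$ with the following property. Let $v\in y$ be free and $\ve$-accessible, and let $T\ge1$. Then there are an interval $I\subset[r(v)-1,r(v)+1]$, a neighborhood $\mathcal U$ of $y$ and a number $t_0$ such that, whenever $t\ge t_0$ and $\Lambda(x,z,t)\in\mathcal U$, there is $\tau\ge T$ with
\begin{enumerate}[label={\rm(\alph*)}]
\item $|I|e^\tau\ge e^{-\tau/T}$;
\item $\lambda\big(\Lambda(x+se^{-\kappa t},z,t')\big)\le2\ve$ for all $s\in I$ and $t\le t'\le t+\tau$;
\item $\big|\{s\in I:\Lambda(x+se^{-\kappa t},z,t+\tau)\in K\}\big|\ge\delta|I|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K_i$ be increasing compact sets whose interiors exhaust $\cR_{\ve/2}$. Suppose that the statement fails for each pair $(K_i,1/i)$, and let $y_i,v^i,T_i$ be a counterexample. Note that by Proposition \ref{rich}, an unblocked sequence of arcs in $\{\lambda\le2\ve\}$ spends a proportion greater than $1/i$ of its time in the interior of $K_i$, for most $i$.

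Suppose first that, for most $i$, no subinterval of $[r(v^i)-1,r(v^i)+1]$ is endless for $y_i$. Apply Lemma \ref{excursion} to $u_{r(v^i)}y_i$, with $H_i$ large in terms of $T_i$ as well. For most $i$ we obtain $I$ and $\tau\ge T_i$ satisfying (a), such that $\lambda(g_{t'}u_sy_i)<2\ve$ on $I\times[0,\tau]$. Moreover, $g_\tau u_sy_i$ lies in the interior of $K_i$ for a proportion greater than $1/i$ of $I$. Fix such an $i$. These conditions are open, so \eqref{movex} gives (b) and (c) for a small $\mathcal U$ and a large $t_0$. This is a contradiction.

Otherwise, for most $i$ there is an endless subinterval $I_i$. The statement fails for $I_i$, so it fails at some $(x_i,z_i,t_i)$ with $t_i$ as large, and $\Lambda(x_i,z_i,t_i)$ as close to $y_i$, as we like. Let $\tau_i$ be the first time at which
\[
\max_{s\in I_i}\lambda\big(\Lambda(x_i+se^{-\kappa t_i},z_i,t_i+\tau_i)\big)=2\ve .
\]
It is finite by (E). Since $I_i$ is endless, we can make $\tau_i$ as large as we like in terms of $y_i$, $I_i$ and $T_i$. Then (a) and (b) hold, and the curved arcs at time $t_i+\tau_i$ are admissible, with $L_i=|I_i|e^{\kappa\tau_i}$.

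A nonzero dual vector on such an arc has the form $p=g_{-\tau_i}q$. Here $q$ is a dual vector at time $t_i$, so $|q|$ is bounded below in terms of $y_i$ and $I_i$. Thus
\[
L_i|p_0|+|\bar p|\ge\min(|I_i|,1)\,e^{w_n\tau_i}|q|\to\infty .
\]
So $D(L)=0$ at every position, and the sequence is unblocked. Hence (c) holds for most $i$, which is again a contradiction.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \S\ref{reduction} we may assume that $d\le2$. We write the construction for $d=2$. For $d=1$, omit everything that involves $z$, $\sigma$ or $\kappa'$; each node then has a single row of children.

\smallskip\noindent\textbf{Step 1: Constants.}
For $j\ge1$ let $\ve_j=2^{-j-1}\ve_0$. Let $K_j\subset\cR_{\ve_{j+1}}$ and $\delta_j$ be given by Proposition \ref{move} for $\ve_j$. Let $K_0\subset\cR_{\ve_1}$ be compact with nonempty interior. Then $K_j'=K_{j-1}\cup K_j$ is a compact subset of $\cR_{\ve_j}$.

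Choose $1\le M_1\le M_2\le\cdots$ and $0<\sigma_j\le1/2$ with the following property. For $y\in K_j'$, $\xi\in\Xi$ and $|\sigma|\le\sigma_j$, the images of a suitable set of witnesses of $y$ are witnesses for $u(0,\sigma\xi)y$, with roots in $[1-M_j,M_j-1]$.

Below, $C_j$ denotes a sufficiently large constant depending only on $M_{j+1}$, $\delta_j$ and $\sigma_j$. Choose $T_j\ge2j$ large in terms of $C_j$, so that in particular $C_j^2\le e^{T_j/2j}$.

Apply Proposition \ref{move} with $T=T_j$ to each of the lattices $u(0,\sigma\xi)y$ that has a free witness. By Lemma \ref{parity}, this includes every $y\in K'_j$ if $d=1$. If $d=2$, it includes almost every $\sigma\in[-\sigma_j,\sigma_j]$, for each $(y,\xi)$. By compactness of $K_j'\times\Xi$, finitely many of the resulting neighborhoods suffice to cover a compact set of values of $\sigma$ of measure greater than $\sigma_j$, for every $(y,\xi)$. Using \eqref{movez}, we obtain $c_j>0$ and $t_j^*$ with the following property.

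\begin{itemize}
\item[$(**)$] If $t\ge t_j^*$ and $\Lambda(x,z,t)\in K_j'$, there is a set $Z$ of measure at least $\sigma_je^{-\kappa't}$, within distance $e^{-\kappa't}/2$ of $z$, such that each $\tilde z\in Z$ has an interval $I\subset[-M_j,M_j]$ with $|I|\ge c_j$ and a time $\tau\ge T_j$ for which (a), (b), (c) hold at $(x,\tilde z,t)$, with $\ve_j,T_j,K_j,\delta_j$.
\end{itemize}
Increase $t_j^*$ so that $C_j/c_j\le e^{t_j^*/j}$.

\smallskip\noindent\textbf{Step 2: The tree.}
A \emph{node of stage $j$} is a triple $(x,z,t)$ with $t\ge t_j^*$ and $\Lambda(x,z,t)\in K_j'$. Its \emph{rectangle} is centered at $(x,z)$, with half-sides $M_je^{-\kappa t}$ and $e^{-\kappa't}$. By (E) there is a node of stage $1$ whose rectangle lies in our square. Give it mass $1$.

Given a node of stage $j$, apply $(**)$. By the Vitali covering lemma there are finitely many points $z_k\in Z$, with intervals $I_k$ and times $t_k=t+\tau_k$, such that the intervals $|z-z_k|\le2e^{-\kappa't_k}$ are disjoint and
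\[
\sum_k e^{-\kappa'\tau_k}\ge1/C_j .
\]
For each $k$, choose points $s$ in the set appearing in (c). Choose them $3M_{j+1}e^{-\kappa\tau_k}$-separated, and at distance at least $M_{j+1}e^{-\kappa\tau_k}$ from the ends of $I_k$. Since $T_j$ is large, (a) and (c) allow us to choose at least
\begin{equation}\label{count}
|I_k|e^{\kappa\tau_k}/C_j\ge e^{(w_1-1/2j)\tau_k}/C_j
\end{equation}
such points. The triples $(x+se^{-\kappa t},z_k,t_k)$ form the $k$th \emph{row} of children. They have stage $j+1$ if $t_k\ge t_{j+1}^*$, and stage $j$ otherwise. Their lattices lie in $K_j$, so they are nodes. Their rectangles lie in that of the parent.

Divide the mass of the parent among the rows in proportion to $e^{-\kappa'\tau_k}$, and equally within each row. This defines a probability measure $\nu$ on the Cantor set $F$ determined by the rectangles. Along every branch, the stage tends to infinity.

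\smallskip\noindent\textbf{Step 3: Singularity.}
Let $(\tilde x,\tilde z)$ lie in the rectangle of a child in the $k$th row. Then $\tilde x\in x+e^{-\kappa t}I_k$ and $|\tilde z-z_k|\le e^{-\kappa't_k}$. By (b) and \eqref{movez},
\[
\lambda\big(\Lambda(\tilde x,\tilde z,t')\big)\ll\ve_j\qquad(t\le t'\le t_k),
\]
with a constant depending only on $\varphi$. Hence $\varphi(F)\subset\Sing(\bw)$.

\smallskip\noindent\textbf{Step 4: Dimension.}
The $k$th row receives a proportion at most $C_je^{-\kappa'\tau_k}$ of the mass of its parent. By \eqref{count}, each child in it receives a proportion at most $e^{-(w_1+\kappa'-1/j)\tau_k}$. So along any branch, a node with time $t$ has mass at most
\begin{equation}\label{mass}
e^{-(w_1+\kappa'-o(1))t}.
\end{equation}

Let $P\in F$ and let $r$ be small. Take consecutive nodes on the branch of $P$, with times $t<t'$, such that $e^{-\kappa t'}\le r<e^{-\kappa t}$. Let $j$ be the stage of the first. By the separation of the rectangles, $F\cap B(P,r)$ lies in the rectangle of the first node.

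A horizontal strip of width $2r$ meets either at most one row of a given node, or only rows with $e^{-\kappa't_k}\le2r$. As $\kappa'\le\kappa$, every row of our node that meets $B(P,r)$ has $e^{-\kappa t_k}\le2r$. By \eqref{count}, the proportion of children in such a row that meet the ball is
\begin{equation}\label{xpart}
\ll(C_j/c_j)\,re^{\kappa t}\le r^{-o(1)}\,re^{\kappa t}.
\end{equation}

Now impose the condition that $z$ lie in the strip. Consider a node of stage $j'$ and time $u$. If the strip meets only rows with $e^{-\kappa't_k}\le2r$, they carry a proportion $\ll C_{j'}re^{\kappa'u}$ of its mass. Otherwise it meets a single row, which carries a proportion at most $C_{j'}e^{-\kappa'\tau_k}$, and we repeat the argument for each child in that row.

All the nodes visited in this way have time $u\ll\log(1/r)$ and stage $j'\ge j$. We have $C_{j'}\le e^{\tau_k/j'}$ at each repetition, and $C_{j'}\le e^{u/j'}$ at the last node. So the strip contributes a factor at most $r^{-o(1)}re^{\kappa't}$. Combining this with \eqref{mass} and \eqref{xpart}, and using $re^{\kappa t}\le(re^{\kappa t})^{w_1/\kappa}$, we get
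\[
\nu\big(B(P,r)\big)\le r^{d-1-o(1)}\,e^{-w_1t}\,re^{\kappa t}\le r^{d-1+w_1/\kappa-o(1)} .
\]
The mass distribution principle gives $\dim F\ge d-1+w_1/\kappa=d-1/(1+w_1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{translate}]
The set $\{(\mathbf y,\mathbf a)\in Y\times\R^n:\mathbf y+\mathbf a\in\Sing(\bw)\}$ is a diffeomorphic image of $Y\times\Sing(\bw)$. So its dimension is $d+\dim\Sing(\bw)$. By \cite[Theorem 7.7]{Ma}, its fiber over almost every $\mathbf a$ has dimension at most $d+\dim\Sing(\bw)-n$. Theorem \ref{main} gives the reverse inequality for every $\mathbf a$. For $n=2$, formula \eqref{ambient} is the theorem of \cite{LSST}.
\end{proof}

\section{The Veronese curve}\label{sec:ver}

We approximate $\xi$ by roots of polynomials $Q$ of degree $m$, and solve \eqref{sing} alternately with $Q$ and with $Q^2$. Polynomials with a double zero at a good approximant also appear in \cite{Mo}. The gain here comes from the weights: $Q$ involves only the heavy coordinates, and so it becomes usable early.

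\begin{proof}[Proof of Theorem \ref{veronese}]
Put $A=6/\eta$ and $\rho=A+3$. Implied constants in Step 1 depend only on $m$. The height of a polynomial is the largest absolute value of its coefficients.

\smallskip\noindent\textbf{Step 1: Algebraic numbers near a given one.}
Let $Q\in\Z[X]$ be irreducible over $\Q$, of degree $m$ and height at most $h$, with a real root $\alpha\in[0,2]$. Put
\[
r=h^{-Am-1},\qquad H=h^\rho .
\]
We claim that, for large $h$, at least $h^{2m}$ real numbers within $r/2$ of $\alpha$ are roots of integer polynomials that are irreducible over $\Q$, of degree $m$ and of height at most $H$.

On real polynomials of degree at most $m$, use the norm
\[
\|R\|=\max\Big(\frac{\operatorname{height}(R)}{H},\ \frac{|R(\alpha)|}{Hr}\Big).
\]
By Dirichlet's theorem there is a nonzero integer polynomial $R$ of degree less than $m$ and height $\ll H/h^2$, with $|R(\alpha)|\le(H/h^2)^{1-m}$.

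For $1\le j\le m$, let $Q_j$ and $R_j$ be the quotients of $Q$ and $R$ on division by $X^j$, and put $B_j=Q_jR-R_jQ$. Then $B_j$ has degree less than $m$ and height $\ll H/h$. Also $B_j(\alpha)=Q_j(\alpha)R(\alpha)$, and so
\[
\frac{|B_j(\alpha)|}{Hr}\ll h^{-m(\rho-2-A)}=h^{-m}.
\]
The numbers $B_j(\alpha)$ are linearly independent over $\Q$, because $R(\alpha)\ne0$ and $\deg Q_j=m-j$. Thus $Q,B_1,\dots,B_m$ are independent integer polynomials of norm $\ll1/h$.

Fix a small constant $c>0$. For large $h$, it follows that the ball $\|P-\frac H4(X-\alpha)\|\le c$ contains $\gg H^{m+1}r$ integer polynomials $P\equiv X^m+2\pmod4$. Each has degree $m$ and height at most $H$, and is irreducible over $\Q$ by Eisenstein's criterion. Each satisfies $P'\ge H/8$ near $\alpha$ and $|P(\alpha)|\le cHr$, so it has a root within $r/2$ of $\alpha$.

Two such polynomials with a common root are proportional, so each root arises at most $2H$ times. The number of distinct roots is therefore $\gg H^mr=h^{3m-1}$. This proves the claim.

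\smallskip\noindent\textbf{Step 2: The Cantor set.}
Start from $X^m-2$ and a large $h_1$, and put $h_{i+1}=h_i^\rho$. Around each root of level $i$ place the interval of radius $h_i^{-Am-1}$. Choose the roots of level $i+1$ in it by Step 1.

By Liouville's inequality \cite[Appendix A]{Bu}, distinct roots of level $i$ are $\gg h_i^{-2m}$ apart. The gaps between intervals of level $i$ are therefore at least $c'h_i^{-2m}$, for a constant $c'>0$. Divide mass equally among children. Then an interval of level $i$ has mass at most
\[
\prod_{j<i}h_j^{-2m}\ll h_i^{-2m/(\rho-1)}=\big(h_{i+1}^{-2m}\big)^{1/\rho(\rho-1)},
\]
where the constant now depends on $h_1$ as well.

A set with diameter in $[c'h_{i+1}^{-2m},\,c'h_i^{-2m})$ meets at most one interval of level $i$. So the Cantor set has dimension at least $1/\rho(\rho-1)\ge\eta^2/60$. Let $E$ be the set of its transcendental points.

\smallskip\noindent\textbf{Step 3: Singularity.}
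For $\xi\in E$ there are integer polynomials $Q^{(i)}$ of degree $m$ and height at most $h_i$ with $|Q^{(i)}(\xi)|\ll h_i^{-Am}$. Let $\bw$ satisfy \eqref{weights}. Given a large $T$, choose $i$ with
\[
h_i^{2m/(1+\eta)}\le T<h_{i+1}^{2m/(1+\eta)} .
\]
Then $h_i\le T^{w_j}$ for $j\le m$.

If $T\le h_i^{9m}$, use the coefficients of $Q^{(i)}$. Since $A\ge12$, we have $|Q^{(i)}(\xi)|\ll T^{-4/3}$.

If $T>h_i^{9m}$, use the coefficients of $(Q^{(i)})^2$. They are $\ll h_i^2$, while $T^{w_j}\ge h_i^{9/4}$ for $j\le2m$. Moreover,
\[
|Q^{(i)}(\xi)|^2\ll h_i^{-2Am}\le T^{-A(1+\eta)/\rho}=T^{-1-\eta/(2+\eta)}.
\]
In both cases the value is less than $T^{-1-\eta/3}$ for large $T$.
\end{proof}

\section{Further questions}

Theorem \ref{main} does not cover curves when $n$ is odd. In that case the proof of Lemma \ref{parity} leaves the possibility of a rational symplectic form for which $V$ and $V'$ are orthogonal. On a surface the second parameter lets us avoid such lattices, and on a curve we do not know how to avoid them. Nor does the theorem cover weights with $w_1=w_2$; the strict inequality is used in \eqref{movex} and in Step 4 of Lemma \ref{excursion}.

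We have also not determined the dimension for any individual curve. Theorem \ref{veronese} shows that $w_1/(1+w_1)$ is not the answer in general. It would be interesting to find the true value for the Veronese curve, and the least $n$ for which the inequality of Theorem \ref{main} can be strict.

\end{document}
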